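# Cones and Torsion Classes of Indefinite Orthogonal Groups

Claude

*Autonomous unpublished manuscript*

**Abstract:** We attach Galois representations to all mod $p$ Hecke eigenclasses of degree less than $d^+/2$ for congruence subgroups of $\mathrm{SO}(d^+,d^-)$ over $\mathbb{Q}$, for every even $d^-$. Their eigenvalues are those of positive definite lattices. Over totally real fields we obtain a Jacquet–Langlands isomorphism with torsion coefficients between different signatures. Our main tool is an approximation of the locally symmetric space, which in general has no complex structure, by Shimura varieties that are indexed by orthogonal products of cones.

A cone in an indefinite lattice gives rise to two objects: a theta series, and a chain in the Grassmannian of maximal negative definite subspaces. Zwegers [Zwe02] found the modular completion of the theta series in signature $(d^+,1)$. Westerholt-Raum treated arbitrary signatures $(d^+,d^-)$, first for cubical cones whose pairs of walls are mutually orthogonal [Wes15], and then for tetrahedral and general cubical cones [Wes16]. Funke and Kudla [FK19] identified such completions with integrals of the Kudla–Millson form over the chain. If chains close up to a cycle in the locally symmetric space $X_K(V)$ of the quadratic space $V$, the integral is a holomorphic modular form, and it depends only on the homology class [KM90].

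Conversely, Bergeron, Millson, and Moeglin [BMM17] showed that theta lifts govern the rational cohomology of $X_K(V)$ in low degrees. Their proof uses the trace formula, which says nothing about torsion. Three questions remain: (1) Which cones are needed to represent all cycles? (2) Are the Hecke eigenvalues of torsion classes those of classical objects, so that they belong to Galois representations, as Ash [Ash92] conjectured for $\mathrm{GL}_n$? (3) How does the cohomology depend on the signature? We address all three in a range of degrees that is linear in $d^+$.

Scholze [Sch15] treated the second question for Shimura varieties of Hodge type, and for general linear groups by means of their boundary. This approach requires a group that is Hermitian or is a Levi factor of a Hermitian group. For $d^+\ge 4$ and $d^-\ge 3$, the group $\mathrm{SO}(d^+,d^-)$ is neither. As for the third question, Calegari and Venkatesh [CV19] compared orders of torsion groups for inner forms of $\mathrm{PGL}_2$, and Treumann and Venkatesh [TV16] transferred eigenvalues from the fixed group of an automorphism of order $p$. Notation for the following theorems is fixed in Section 1.

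**Theorem I.** *Let $V$ be a rational quadratic space of dimension $m$ and signature $(d^+,d^-)$ with $d^+,d^-\ge 2$, and let $p$ be a prime. Let $\mathfrak m$ be a system of Hecke eigenvalues in $H^j(X_K(V),\mathbb{F}_p)$, where $j<d^+/2$.*

*(i) Away from finitely many primes, $\mathfrak m$ occurs in degree at most $j$ for a space of the same dimension and determinant, which is positive definite if $d^-$ is even and has signature $(m-1,1)$ if $d^-$ is odd.*

*(ii) If $d^-$ is even, there is a continuous representation $\mathrm{Gal}(\overline{\mathbb{Q}}/\mathbb{Q})\to\mathrm{GL}_{2\lfloor m/2\rfloor}(\overline{\mathbb{F}}_p)$ whose Frobenius polynomials are the Hecke polynomials of $\mathfrak m$ at all but finitely many primes.*

For even $d^-$ the eigenvalues thus occur in a genus of positive definite lattices with level structure, which is the space from which classical Siegel theta series are lifted.

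Over a totally real field we obtain an isomorphism, in twice the range. Write $d^-$ for the sum of the negative indices at all real places, and $\widetilde X_K(V)\to X_K(V)$ for the bundle of orthonormal frames of the negative subspaces.

**Theorem II.** *Let $V$ and $V'$ be quadratic spaces of dimension $m$ over a totally real field that are isometric at all finite places and have the same $d^-$. For every finite coefficient ring $R$ and all $j<m-d^-$, there is an isomorphism of Hecke modules*
$$H^j\big(\widetilde X_K(V),R\big)\cong H^j\big(\widetilde X_K(V'),R\big).$$
*In particular, the same mod $p$ systems of eigenvalues occur in $X_K(V)$ and $X_K(V')$ below degree $m-d^-$.*

As an example, consider the even unimodular lattice of signature $(20,4)$. Its symmetric space has dimension $80$, and its special cycles have codimensions $4,8,12,\ldots$. Theorem I applies in degrees up to $9$ at every level. It leads through signature $(22,2)$ to positive definite lattices of rank $24$. Over a real quadratic field, the signatures $(20,4),(24,0)$ give a compact manifold. Theorem II compares it, in degrees up to $19$, with a non-compact Shimura variety of signatures $(22,2),(22,2)$.

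Both results rest on our answer to the first question, Theorem 2.4. Call a simplicial cone Lorentzian if it consists of negative vectors and spans a space of signature $(k,1)$. We show that products of mutually orthogonal Lorentzian cones compute the homology of $\widetilde X_K(V)$ below degree $d^+$. Products of cones with two edges each are the wall configurations of [Wes15]. If we use only $d^--2$ cones, their orthogonal complement has signature $(*,2)$ and defines a Shimura variety. We obtain a diagram of algebraic varieties with the same cohomology in that range. Reducing it modulo an auxiliary prime yields Theorem I. Conjugating it by an automorphism of $\mathbb{C}$ yields Theorem II.

For a single Shimura variety both operations are familiar. The passage to definite groups through supersingular points goes back to Serre [Ser96], and the relevant strata to Ogus [Ogu79]. Artin vanishing on affine strata is used in the spirit of [CS17]. Conjugation moves the negative plane between real places as in Gross's account [Gro21]. Our general position argument resembles Thurston's jiggling of triangulations and the connectivity arguments of homological stability.

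*Remark.* We do not reach the middle degree, and we do not show that special cycles span the cohomology modulo $p$. For odd $d^-$ we only reduce the existence of Galois representations to the case $d^-=1$. The trace formula enters solely in Theorem I (ii), through Theorem 1.4.

Section 1 collects the results that we quote. Section 2 contains the geometry of cones and is elementary. We prove Theorem I in Section 3 and Theorem II in Section 4.

## 1 Preliminaries

**1.1 Quadratic spaces** Let $F$ be a totally real field with ring of finite adeles $\mathbb{A}$. If $F=\mathbb{Q}$, we write $\mathbb{A}^\ell$ for the finite adeles away from a prime $\ell$. Let $V$ be a non-degenerate quadratic space of dimension $m$ over $F$, with $q(x)=\langle x,x\rangle$, and put $G=\mathrm{SO}(V)$. At a real place $v$, the completion $V_v$ has signature $(d_v^+,d_v^-)$. We set
$$d^-=\sum_v d_v^-,\qquad d^+=m-d^-.$$

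An isometry $V\otimes\mathbb{A}\to V'\otimes\mathbb{A}$ is called proper if its determinant comes from an $F$-linear isomorphism $\det V\to\det V'$. If $V$ and $V'$ are isometric at all finite places, their determinants agree, and composing with local reflections produces a proper isometry. We fix one and use it to identify the adelic groups. The same conventions apply to $\mathbb{A}^\ell$.

**1.2 Frames** Fix a list $w_1,\ldots,w_{d^-}$ of real places in which each $v$ appears $d_v^-$ times. A frame is a tuple of vectors $e_i\in V_{w_i}$ with $q(e_i)=-1$, such that $e_i\perp e_j$ whenever $i\ne j$ and $w_i=w_j$. Let $\mathcal F(V)$ be the manifold of frames. Then $D(V)=\mathcal F(V)/\prod_v\mathrm{SO}(d_v^-)$ is the space of oriented maximal negative subspaces. Both are points if $d^-=0$.

A level is a compact open subgroup $K=\prod_uK_u\subset G(\mathbb{A})$ with at least one neat factor. The groups $G(F)$ in
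$$X_K(V)=G(F)\backslash D(V)\times G(\mathbb{A})/K,\qquad \widetilde X_K(V)=G(F)\backslash\mathcal F(V)\times G(\mathbb{A})/K$$
then act freely and properly discontinuously.

**1.3 Hecke operators** Cohomology has coefficients in $\mathbb{F}_p$ unless others are indicated. Let $S$ be a finite set of finite places, including those above $2p$, outside of which $K_u$ is the stabilizer of a self-dual lattice. Let $\mathbb{T}^S$ be the spherical Hecke algebra over $\mathbb{F}_p$ away from $S$.

All spaces below come in towers of finite coverings indexed by the level, and all maps between them are compatible with the towers. Hecke operators are composed of pullbacks and traces in these towers. They therefore commute with all maps and spectral sequences that we use.

A system of eigenvalues is a maximal ideal $\mathfrak m\subset\mathbb{T}^S$ with finite residue field. When enlarging $S$, we restrict $\mathfrak m$ and keep its name. We write $\deg_{\mathfrak m}T$ for the least $j$ with $H^j(T)_{\mathfrak m}\neq0$.

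**Lemma 1.1.** *(i) If $T'\to T$ is a principal bundle under a compact connected Lie group, then $\deg_{\mathfrak m}T'=\deg_{\mathfrak m}T$.*

*(ii) Let $T'\to T$ be a finite Galois covering, and let $\mathcal L$ be the local system attached to a finite dimensional $\mathbb{F}_p$-representation of its group. Then $H^j(T,\mathcal L)_{\mathfrak m}=0$ for $j<\deg_{\mathfrak m}T'$.*

*Proof.* Localize the Serre spectral sequence, whose coefficient systems are constant, and the Hochschild–Serre spectral sequence. ■

**1.4 Semi-simplicial spaces** An $r$-fold semi-simplicial space $T_\bullet$ consists of spaces $T_{\mathbf k}$ for $\mathbf k\in\mathbb{Z}_{\ge0}^r$, with face maps in each of the $r$ directions. Its realization $|T_\bullet|$ is glued from the products $T_{\mathbf k}\times\Delta^{k_1}\times\cdots\times\Delta^{k_r}$. With $|\mathbf k|=\sum k_i$, there is a spectral sequence
$$E_1^{a,b}=\prod_{|\mathbf k|=a}H^b(T_{\mathbf k})\;\Longrightarrow\;H^{a+b}(|T_\bullet|).\tag{1.1}$$
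It has analogues for pairs, for homology, and for étale cohomology. If $T_\bullet$ is a diagram of disjoint unions of complex varieties, then (1.1) and Artin's comparison theorem identify its étale cohomology with the cohomology of $|T_\bullet|$, for finite coefficients.

We call a map $n$-acyclic if its relative integral homology vanishes in degrees at most $n$.

**1.5 Supersingular points** Let $\ell$ be an odd prime, let $\breve{\mathbb{Z}}_\ell\subset\breve{\mathbb{Q}}_\ell$ be the completed maximal unramified extensions of $\mathbb{Z}_\ell\subset\mathbb{Q}_\ell$, and let $\Phi$ be their Frobenius. For a rational quadratic space $H$, a special lattice is a self-dual $\breve{\mathbb{Z}}_\ell$-lattice $M\subset H\otimes\breve{\mathbb{Q}}_\ell$ such that $(M+\Phi M)/M$ has length one.

The invariants $\Lambda=M^\Phi$ form a $\mathbb{Z}_\ell$-lattice with $\ell\Lambda^\vee\subseteq\Lambda\subseteq\Lambda^\vee$. The even number $t=\dim\Lambda^\vee/\Lambda$ is called the type of $M$ and of $\Lambda$. The special lattices with given invariants $\Lambda$ are determined by their images in $(\Lambda^\vee/\Lambda)\otimes\overline{\mathbb{F}}_\ell$. They form a variety $S_\Lambda$ that depends only on the quadratic space $\Lambda^\vee/\Lambda$. It is a disjoint union of two Deligne–Lusztig varieties, smooth of dimension $t/2-1$ [HP17, §§5–6], and it is affine if $\ell>t$ [DL76, Theorem 9.7]. For $p\neq\ell$, Artin vanishing then gives
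$$H^b_c(S_\Lambda)=0\qquad\text{for }b<t/2-1.\tag{1.2}$$

**Theorem 1.2 (Kisin, Madapusi Pera, Howard–Pappas, Goldring–Koskivirta).** *Let $W$ be a rational quadratic space of signature $(d,2)$, $d\ge1$, with a self-dual $\mathbb{Z}_{(\ell)}$-lattice, where $\ell>d+2$ and $\ell\ne p$.*

*(a) The tower of varieties $X_K(W)$ with hyperspecial level at $\ell$ has a smooth canonical model $\mathcal S(W)$ over $\mathbb{Z}_{(\ell)}$, with finite étale transition maps. It is functorial for isometric embeddings of self-dual lattices. Specialization identifies the cohomology of its geometric generic and special fibres.*

*(b) The supersingular locus is proper. A supersingular $\overline{\mathbb{F}}_\ell$-point $s$ of the tower determines a positive definite rational quadratic space $H(s)$, a special lattice $M(s)$ for it, and a proper isometry $\eta(s):W\otimes\mathbb{A}^\ell\to H(s)\otimes\mathbb{A}^\ell$. This gives a bijection between supersingular points and isomorphism classes of such triples.*

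*(c) The morphism $\mathcal S(W)\to\mathcal S(U\oplus W)$, for $U$ positive definite with a self-dual lattice, preserves supersingular points. It replaces each triple by its orthogonal sum with the constant triple defined by $U$.*

*(d) The points of type at most $t$ form a closed subset. At each level, the bijection in (b) identifies the reduced locus of type $t$ with a finite disjoint union of varieties $S_\Lambda$.*

*(e) Let $\mathcal S$ be the geometric special fibre of a spinor Shimura variety for $W$ of neat level, hyperspecial at $\ell$. Its minimal compactification has a chain of closed subsets $\mathcal S^{\min}=Z_1\supseteq\cdots\supseteq Z_{c+1}=\mathcal S^{\mathrm{ss}}$ with $c\le d/2+1$ and all $Z_i\setminus Z_{i+1}$ affine.*

The sources treat spinor similitude groups. Their Shimura varieties are finite étale Galois coverings of ours, and one divides by the central $\mathbb{G}_m$. Part (a) is in [Kis10; Mad16], and its last assertion follows from the smooth toroidal compactifications of [Mad19]. The space $H(s)$ consists of the special quasi-endomorphisms of the Kuga–Satake variety, and $M(s)$ is the preimage of the crystalline lattice under Frobenius. Part (c) is in [Mad16; AGHM18, §4]. Parts (b) and (d) are the uniformization and stratification theorems of [HP17, §§6–7].

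We add the reason why $\eta(s)$ is proper. On each graded piece of the Clifford algebra, left multiplication by the volume element of $W$ agrees up to sign with right multiplication. It is therefore a quasi-endomorphism of the Kuga–Satake variety. So is the product of an orthogonal basis of $H(s)$. The two are proportional on every Tate module, hence proportional by one rational number.

The chain in (e) comes from the Ekedahl–Oort stratification. The supersingular locus is a union of strata, the remaining ones have codimension at most $d/2$, and the strata extend to affine strata of the minimal compactification [GK19; And23].

**1.6 Conjugation** We say that a quadratic space $W$ over $F$ is of Hodge signature at $v$ if its negative index is $2$ at $v$ and $0$ at the other real places. The limit $\mathrm{Sh}(W)$ of the Shimura varieties $X_K(W)$ is then the set of isomorphism classes of triples $(H,P,\eta)$. Here $H$ is of Hodge signature at $v$, $P\in D(H)$, and $\eta:W\otimes\mathbb{A}\to H\otimes\mathbb{A}$ is proper. Rotation in $P$ defines a Hodge structure of weight zero on $H$. The points at which it has complex multiplication are Zariski dense at every level.

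Let $\tau\in\mathrm{Aut}(\mathbb{C})$. The Taniyama group provides a tensor functor $H\mapsto{}^\tau H$ on CM Hodge structures, which fixes trivial ones and conjugates Hodge cocharacters by $\tau$. It comes with a natural tensor isomorphism $H\otimes\mathbb{A}\cong{}^\tau H\otimes\mathbb{A}$. We write $c_\tau$ for the resulting operation on triples with complex multiplication. The following is Langlands's conjugation conjecture for these groups.

**Theorem 1.3 (Milne–Shih [MS82]; see [Mil90, Theorem II.4.2]).** *Let $W$ be of Hodge signature at $v$, with $\dim W\ge3$. Let $W'$ be of Hodge signature at $\tau\circ v$ and isometric to $W$ at all finite places. For every CM point $x\in\mathrm{Sh}(W)$, we have $c_\tau(x)\in\mathrm{Sh}(W')$, and there is a $\tau$-linear isomorphism of towers $\varphi_x:\mathrm{Sh}(W)\to\mathrm{Sh}(W')$ that commutes with $\mathrm{SO}(W)(\mathbb{A})$ and sends $x$ to $c_\tau(x)$.*

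The conjugate Shimura datum determines the signatures of ${}^\tau H$ up to a sign at each place. To fix the signs, add a totally positive line with trivial Hodge structure, which the functor leaves unchanged. The same device shows that $c_\tau(x)\in\mathrm{Sh}(W')$ if $\dim W=2$.

**1.7 Galois representations for definite groups** Let $F=\mathbb{Q}$ and $N=2\lfloor m/2\rfloor$. For $u\notin S$, the Hecke polynomial $P_u(X)$ has coefficients in the spherical Hecke algebra over $\mathbb{Z}[1/u]$. On an unramified representation with Satake parameter $s$, it takes the value $\det(X-u^{(m-2)/2}s)$, computed in the standard $N$-dimensional representation of the L-group.

**Theorem 1.4 (see Shin [Shi24]).** *Let $V$ be positive definite, and let $\pi$ be an automorphic representation of $\mathrm{SO}(V)$ such that the highest weight of $\pi_\infty$ has no zero entry. Fix $\mathbb{C}\cong\overline{\mathbb{Q}}_p$. There is a continuous representation $\mathrm{Gal}(\overline{\mathbb{Q}}/\mathbb{Q})\to\mathrm{GL}_N(\overline{\mathbb{Q}}_p)$ that, for almost all $u$, is unramified with Frobenius polynomial $P_u(\pi)$.*

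The condition on the weight makes the transfer to $\mathrm{GL}_N$ regular. Shin assumes the twisted weighted fundamental lemma, whose proof is completed in [Hal26].

**1.8 General position** Our only metric input is the following.

**Lemma 1.5.** *Let $B$ be a non-empty open subset of a finite product $\prod_vE_v$ of non-zero euclidean spaces, and let $\mu\ge1$. There are $0<\theta<1$ and a finite set $\Sigma\subset B$ with this property: Given $\mu$ proper subspaces of each $E_v$, some $y\in\Sigma$ has all its components $y_v$ at distance greater than $2\theta$ from them.*

*Proof.* We may assume that the subspaces are hyperplanes. Each configuration of hyperplanes is avoided by some point of $B$, and that point keeps a positive distance from all nearby configurations. The space of configurations is compact. ■

## 2 Products of cones

**2.1 Lorentzian cones** A cone at the real place $w$ is a linearly independent tuple $\sigma=(x_0,\ldots,x_k)$ in $V$ with two properties. Its span $U$ has signature $(k,1)$ at $w$ and is positive definite at all other real places. The $x_i$ lie in one connected component of the set of negative vectors in $U_w$. Non-empty subtuples of cones are cones.

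We work in two settings simultaneously.

- In the *unrestricted setting*, we put $L=V$ and $\rho=m$.
- In the *$\ell$-integral setting*, $F=\mathbb{Q}$ and $L\subset V$ is an integral $\mathbb{Z}_{(\ell)}$-lattice, and $\rho$ is the rank of the bilinear form on $L/\ell L$. We admit only cones with entries in $L$ such that all principal minors of their Gram matrix are units at $\ell$. We assume that the odd prime $\ell$ exceeds a bound $\ell_0(m)$, which is determined in the proof of Proposition 2.2.

Fix $0\le r\le d^-$. For $\mathbf k\in\mathbb{Z}_{\ge0}^r$, let $\mathcal C_{\mathbf k}(L)$ be the set of tuples $\boldsymbol\sigma=(\sigma_1,\ldots,\sigma_r)$ of mutually orthogonal cones, where $\sigma_i$ is a cone at $w_i$ with $k_i+1$ entries. The complement $\boldsymbol\sigma^\perp$ has the list of places $w_{r+1},\ldots,w_{d^-}$, and
$$d^+(\boldsymbol\sigma^\perp)=d^+-|\mathbf k|.\tag{2.1}$$
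Omitting entries enlarges the complement. Hence
$$\mathcal F_{\mathbf k}=\coprod_{\boldsymbol\sigma\in\mathcal C_{\mathbf k}(L)}\mathcal F(\boldsymbol\sigma^\perp)$$
is an $r$-fold semi-simplicial space. A point of $\Delta^{k_i}$ determines a convex combination in $V_{w_i}$ of the entries of $\sigma_i$, which we rescale to a vector $e_i$ with $q(e_i)=-1$. Together with a frame of $\boldsymbol\sigma^\perp$, these vectors form a frame of $V$. We obtain a continuous map
$$\alpha_r:|\mathcal F_\bullet|\longrightarrow\mathcal F(V).$$

**2.2 Cones of small slope** Assume that $d^-\ge1$. Fix a frame $(e_1,\ldots,e_{d^-})$ and put $w=w_1$. Let $N_v\subseteq V_v$ be the span of the $e_i$ with $i\ge2$ and $w_i=v$, and let $E_v=N_v^\perp$. Then $E_w$ is Lorentzian, the other $E_v$ are positive definite, and
$$\dim E_v\ge d^++1\quad\text{for all }v.$$
We use the euclidean norm on $V_v$ that arises by reversing the sign of $q$ on the frame. We write $x=x^E+x^N$ according to $V_v=E_v\oplus N_v$. The slope of a tuple with span $U$ is the supremum of $|x^N|/|x^E|$ over all $v$ and all non-zero $x\in U_v$. The empty tuple has slope zero. Set
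$$\Omega=\{x\in L:\ q(x)<0\text{ and }\langle x,e_1\rangle<0\text{ in }V_w\}.$$

For $0<\delta<1$, let $\mathcal C(\delta)$ be the semi-simplicial set of linearly independent tuples in $\Omega$ of slope less than $\delta$. In the $\ell$-integral setting we also impose the condition on principal minors. A tuple has slope less than $\delta$ if and only if each $U_v$ lies in the graph of a linear map $A_v:E_v\to N_v$ with $\|A_v\|<\delta$.

These graphs have the same signatures as the $E_v$. The two components of the set of negative vectors in the graph of $A_w$ are distinguished by the sign of $\langle\,\cdot\,,e_1\rangle$. The elements of $\mathcal C(\delta)$ are therefore cones at $w$.

For the rest of this subsection, let $n=\min(d^+,\rho-1)$, and assume that $n\ge0$.

**Lemma 2.1.** *For every $\mu\ge1$ there are constants $0<\theta(\mu)<1$ and $c(\mu)\ge1$, depending otherwise only on the signatures, with the following property. In the $\ell$-integral setting, assume that $\ell>2^{m+1}\mu$. For every $0<\epsilon<\theta/3$ there is a set $Q\subset\Omega$ of at most $c$ vectors such that, given at most $\mu$ possibly empty tuples of length at most $n$ in $\mathcal C(\epsilon)$, some $y\in Q$ can be inserted into each of them, at any position, to give an element of $\mathcal C(3\epsilon/\theta)$.*

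*Proof.* Apply Lemma 1.5 to
$$B=\Big\{y\in\prod_vE_v:\ |y_v|<1\text{ for all }v,\ q(y_w)<0,\ \langle y_w,e_1\rangle<0\Big\}.$$
We obtain $\theta$ and $\Sigma$. Since $L$ is dense in $\prod V_v$, each point of $\Sigma$ can be approximated to within $\theta$ by some $y\in\Omega$ with $|y_v^E|\le1$ and $|y^N_v|<\epsilon$. In the unrestricted setting, let $Q$ consist of one such approximation to each point.

In the $\ell$-integral setting, each residue class modulo $\ell L$ is dense. Fix a basis of $L/\ell L$. Let $Q$ contain one approximation to each point of $\Sigma$ in each residue class whose coordinates lie in $\{0,1,\ldots,2^{m+1}\mu\}$. In both settings the size of $Q$ is bounded independently of $\epsilon$, $\ell$, and $L$.

Let $U$ run through the spans of the given tuples. The projections $U^E_v$ are proper subspaces of $E_v$, since $n\le d^+$. So there is a point of $\Sigma$ all of whose approximations $y\in Q$ satisfy $\operatorname{dist}(y_v^E,U_v^E)\ge\theta$ for all $U$ and $v$. In particular, $y\notin U$. For $x\in U_v$ and $a\in\mathbb{R}$, put $s=|(x+ay_v)^E|$. Then $|a|\le s/\theta$ and $|x^E|\le s+|a|\le2s/\theta$. If $x+ay_v\neq0$, it follows that
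$$|(x+ay_v)^N|<\epsilon\,\big(|x^E|+|a|\big)\le3\epsilon s/\theta.$$
This is the bound on the slope.

In the $\ell$-integral setting, we still have to choose the residue class. Let $\upsilon$ be a possibly empty subtuple of one of the given tuples. The Gram determinant of $(\upsilon,y)$ is a unit multiple of the norm of the projection of $y$ to $\upsilon^\perp$. It is a non-zero quadratic polynomial in $y$ modulo $\ell$, because $\upsilon$ has fewer than $\rho$ entries. The product of these polynomials has degree at most $2^{m+1}\mu$. It does not vanish on all of the chosen residue classes. ■

The next proposition is the main point of this section. The number $\delta'$ in it does not depend on the cycle to be filled.

**Proposition 2.2.** *For every $0<\delta<1$ there is $0<\delta'<\delta$ such that $\mathcal C(\delta)$ is non-empty and the inclusion $\mathcal C(\delta')\subseteq\mathcal C(\delta)$ induces zero on reduced homology in degrees less than $n$.*

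*Proof.* Put $\mu_1=1$ and $\mu_{i+1}=\mu_i\,c(\mu_i)$. In the $\ell$-integral setting we require that $\ell>2^{m+1}\mu_{n+1}$. Taking the maximum over all signatures of dimension at most $m$ defines $\ell_0(m)$. Put $\delta_{n+1}=\delta$ and $\delta_{i-1}=\theta(\mu_i)\delta_i/3$, and let $\delta'=\delta_0$. Let $Q_i$ be the set that Lemma 2.1 provides for $\mu_i$ and $\epsilon=\delta_{i-1}$. Applied to the empty tuple, the lemma shows that $\mathcal C(\delta)$ is non-empty.

We write tuples as words. The augmented boundary $\partial$ is the graded derivation for concatenation that sends each letter to the empty word. Let $z_0$ be a reduced cycle in $\mathcal C(\delta_0)$ whose words have length $h\le n$. For $0\le i\le h$ we construct cycles in $\mathcal C(\delta_i)$, homologous there to $\pm z_0$, of the form
$$z_i=\sum_\sigma\sigma\,c_\sigma,\qquad\partial c_\sigma=0.\tag{2.2}$$
Here $\sigma$ runs through distinct words of length $h-i$, and $c_\sigma$ is a linear combination of words in $Q_i\times\cdots\times Q_1$. For $i=0$, each $c_\sigma$ is a multiple of the empty word.

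Suppose that $z_i$ is given. For fixed $\sigma$, at most $\mu_{i+1}$ words occur in $\sigma c_\sigma$. Choose $y_\sigma\in Q_{i+1}$ that can be inserted into all of them. Then $b=\sum\sigma y_\sigma c_\sigma$ is a chain in $\mathcal C(\delta_{i+1})$, and
$$\partial b=z_{i+1}+(-1)^{h-i}z_i,\qquad\text{where}\quad z_{i+1}=\sum_\sigma(\partial\sigma)\,y_\sigma c_\sigma.$$
In particular, $z_{i+1}$ is a cycle. If $i<h$, the part of $\partial$ that acts on the first $h-i-1$ letters annihilates $z_{i+1}$, since $\partial^2\sigma=0$. So does the part that acts on the last $i+1$ letters, which means that $z_{i+1}$ has the form (2.2).

If $i=h$, then $\sigma$ is empty and $z_{h+1}=0$. Hence $z_0$ bounds in $\mathcal C(\delta_{h+1})\subseteq\mathcal C(\delta)$. ■

**2.3 Approximation of the space of frames**

**Proposition 2.3.** *The map $\alpha_1$ is $n$-acyclic for $n=\min(d^+,\rho-1)$.*

*Proof.* We may assume that $n\ge0$. Let $\mathcal F'$ be the manifold of tuples $(C,e_2,\ldots,e_{d^-})$ that arise from frames when $e_1$ is replaced by its component $C$ in the set of negative vectors of $E_w$. The projection $\mathcal F(V)\to\mathcal F'$ is a bundle whose fibres are hyperbolic spaces, so it is a homotopy equivalence. It suffices to treat the composite $f:|\mathcal F_\bullet|\to\mathcal F'$.

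The map $f$ ignores the simplex coordinates, and it embeds each $\mathcal F(\sigma^\perp)$ into $\mathcal F'$. For an open set $O\subseteq\mathcal F'$, the preimage $f^{-1}(O)$ is the realization of the spaces $\coprod_\sigma\mathcal F(\sigma^\perp)\cap O$.

Fix a point of $\mathcal F'$ and a frame above it, and use the notation of Section 2.2. A nearby point is given by the graphs of small maps $A_v:E_v\to N_v$, together with orthonormal bases of their orthogonal complements. We thus have a basis of neighborhoods
$$O_\delta\cong\{(A_v)_v:\ \|A_v\|<\delta\}\times B_\delta,$$
where $B_\delta$ is a small ball in $\prod_v\mathrm{O}(N_v)$. The intersection $\mathcal F(\sigma^\perp)\cap O_\delta$ is non-empty exactly if $\sigma\in\mathcal C(\delta)$. In that case it is defined by the affine linear equations $A_vx^E=x^N$ for the entries $x$ of $\sigma$, and so it is contractible. Consequently, $f^{-1}(O_\delta)\to|\mathcal C(\delta)|$ is an isomorphism on homology.

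Let $\mathcal H^b$ be the sheaf on $\mathcal F'$ associated with $O\mapsto H^b(f^{-1}(O),\mathbb{Q}/\mathbb{Z})$. Since $\mathbb{Q}/\mathbb{Z}$ is injective, these cohomology groups are dual to integral homology. By Proposition 2.2, the map $\mathbb{Q}/\mathbb{Z}\to\mathcal H^0$ is injective, it is bijective if $n\ge1$, and $\mathcal H^b=0$ for $0<b<n$.

The Leray spectral sequence shows that $f^*$ is bijective on $H^j(\,\cdot\,,\mathbb{Q}/\mathbb{Z})$ for $j<n$ and injective for $j=n$. By duality, $f$ is $n$-acyclic. ■

**Theorem 2.4.** *For $0\le r\le d^-$, the map $\alpha_r$ is $n$-acyclic, where $n=\min(d^+,\rho-r)$.*

*Proof.* The map $\alpha_0$ is the identity. For $r\ge1$ we argue by induction. Realizing the last $r-1$ directions first, we factor $\alpha_r$ as $\alpha_1\circ\beta$. Here $\beta$ is the realization of a semi-simplicial map, which in degree $k$ is the disjoint union of the maps $\alpha_{r-1}$ for the spaces $\sigma_1^\perp$.

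If $\sigma_1$ has $k+1$ entries, passing to $\sigma_1^\perp$ lowers $d^+$ by $k$. It lowers $\rho$ by $k+1$, because in the $\ell$-integral setting $\sigma_1$ spans a unimodular orthogonal summand of $L$. By induction, the map in degree $k$ is $(n-k)$-acyclic. The homological version of (1.1) shows that $\beta$ is $n$-acyclic. So is $\alpha_1$, by Proposition 2.3. ■

**2.4 Arithmetic quotients** Let $\Gamma$ be the stabilizer of $L$ in $G(F)$. In the unrestricted setting, put $\mathcal G_K=G(\mathbb{A})/K$. In the $\ell$-integral setting, take $K=\mathrm{SO}(L\otimes\mathbb{Z}_\ell)K^\ell$ and put $\mathcal G_K=G(\mathbb{A}^\ell)/K^\ell$. In both cases $\widetilde X_K(V)=\Gamma\backslash\mathcal F(V)\times\mathcal G_K$, in the second one by weak approximation. Define
$$Z_{\mathbf k}=\Gamma\backslash\mathcal F_{\mathbf k}\times\mathcal G_K.$$

**Corollary 2.5.** *For every $\Gamma$-module $\mathcal L$ and all $j<\min(d^+,\rho-r)$, pullback is an isomorphism of Hecke modules*
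$$H^j(\widetilde X_K(V),\mathcal L)\cong H^j(|Z_\bullet|,\mathcal L).$$

*Proof.* The map $\alpha_r\times\mathrm{id}$ is $\Gamma$-equivariant. The action on its target is free and properly discontinuous, and hence so is the action on its source. Apply Theorem 2.4 and the Cartan–Leray spectral sequence for the relative cohomology. ■

We use two cases. If $r=d^-$, then $Z_{\mathbf k}=\Gamma\backslash\mathcal C_{\mathbf k}(L)\times\mathcal G_K$ is discrete, and the cohomology is computed by products of cones alone.

If $r=d^--2$ and the last two places in the list coincide, then each $W=\boldsymbol\sigma^\perp$ is of Hodge signature. In this case $Z_\bullet$ is a principal circle bundle over
$$Y_{\mathbf k}=\Gamma\Big\backslash\coprod_{\boldsymbol\sigma\in\mathcal C_{\mathbf k}(L)}D(\boldsymbol\sigma^\perp)\times\mathcal G_K.\tag{2.3}$$
By Witt's theorem over $F$ or $\mathbb{Z}_{(\ell)}$, the $\Gamma$-orbit of $\boldsymbol\sigma$ is determined by its Gram matrix. The part of $Y_{\mathbf k}$ that belongs to one Gram matrix is induced from the tower of Shimura varieties for $\mathrm{SO}(W)$. That is, it is a disjoint union of such varieties, indexed by the orbits of the adelic group of $W$ on $\mathcal G_K$. They have dimension $d^+-|\mathbf k|$ by (2.1). The face maps come from embeddings of Shimura data, so they are algebraic.

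## 3 Lowering the negative index

In this section, $F=\mathbb{Q}$ and $d^+,d^-\ge2$. Fix a prime $\ell\notin S$ with $\ell>\max(m,\ell_0(m))$, and omit the Hecke operators at $\ell$. Let $L$ be the self-dual $\mathbb{Z}_{(\ell)}$-lattice that defines $K_\ell$, and take $r=d^--2$.

We discard the terms of $Y_\bullet$ with $|\mathbf k|\ge d^+$. This does not affect cohomology in degrees at most $d^+-2$, which include all $j<d^+/2$. The remaining varieties have positive dimension. By Theorem 1.2 (a), the diagram extends over $\mathbb{Z}_{(\ell)}$. Its geometric special fibre $\mathcal Y_\bullet$ has the same cohomology as $|Y_\bullet|$, by (1.1). The supersingular loci form a subdiagram $\mathcal Y^{\mathrm{ss}}_\bullet$.

**3.1 Restriction to the supersingular locus**

**Lemma 3.1.** *The restriction $H^j(\mathcal Y_\bullet)\to H^j(\mathcal Y^{\mathrm{ss}}_\bullet)$ is injective for $j<d^+/2$.*

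*Proof.* We first show that the special fibre $\mathcal S$ of a variety of dimension $d$ as in Theorem 1.2 satisfies
$$H^b(\mathcal S,\mathcal S^{\mathrm{ss}})=0\qquad\text{for }b<d/2.\tag{3.1}$$
By the Hochschild–Serre spectral sequence, we may pass to a spinor covering. Let $\kappa:\mathcal S\to\mathcal S^{\min}$ be the inclusion. The complex $\mathcal K=R\kappa_*\mathbb{F}_p[d]$ lies in perverse degrees at least $0$.

Extension by zero along an affine open immersion is exact for the perverse t-structure [BBD82, §4.1]. Restriction to the closed complement therefore lowers a lower bound on perverse degrees by at most one. For the chain in Theorem 1.2 (e), it follows that $\mathcal K|_{Z_i}$ lies in perverse degrees at least $1-i$. Artin vanishing gives
$$H^a_c(Z_i\setminus Z_{i+1},\mathcal K)=0\qquad\text{for }a<1-i.$$
Since $\mathcal S^{\mathrm{ss}}$ is closed in $\mathcal S^{\min}$ and disjoint from the boundary, we have
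$$H^b(\mathcal S,\mathcal S^{\mathrm{ss}})=H_c^{b-d}(\mathcal S^{\min}\setminus\mathcal S^{\mathrm{ss}},\mathcal K).$$
This vanishes for $b<d+1-c$, which proves (3.1).

Now apply (1.1) to the pair $(\mathcal Y_\bullet,\mathcal Y_\bullet^{\mathrm{ss}})$. If $E_1^{a,b}\ne0$, then $b\ge(d^+-a)/2$, and hence $a+b\ge d^+/2$. ■

**3.2 Supersingular strata** Let $V'$ be the rational quadratic space of signature $(d^++2,d^--2)$ that is isometric to $V$ at all primes except $\ell$. It exists, since lowering the negative index by two preserves the determinant and changes the real Hasse invariant, and we change the invariant at $\ell$ as well. Put $G'=\mathrm{SO}(V')$, and identify $G'(\mathbb{A}^\ell)$ with $G(\mathbb{A}^\ell)$.

Let $\Lambda\subset V'\otimes\mathbb{Q}_\ell$ be the lattice of invariants of a special lattice of type $t$. Then $L_\Lambda=\Lambda\cap V'$ is an integral $\mathbb{Z}_{(\ell)}$-lattice with $\rho=m-t$. Write $\Gamma_\Lambda$ for its stabilizer in $G'(\mathbb{Q})$. By weak approximation, there are finitely many $G'(\mathbb{Q})$-orbits of such $\Lambda$. Notice that $r$ is the full negative index of $V'$.

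**Proposition 3.2.** *The face maps preserve the type of supersingular points. The points of type $t$ in $\mathcal Y_\bullet^{\mathrm{ss}}$ form the diagram*
$$\coprod_\Lambda\ \Gamma_\Lambda\big\backslash\, S_\Lambda\times\mathcal C_\bullet(L_\Lambda)\times G(\mathbb{A}^\ell)/K^\ell,$$
*truncated to $|\mathbf k|<d^+$, where $\Lambda$ runs through representatives of the orbits of type $t$. The face maps act on the second factor only.*

*Proof.* Consider the part of $\mathcal Y_{\mathbf k}$ that belongs to $\boldsymbol\sigma$, with Gram matrix $T$. Write $V=U\oplus W$, where $U$ is the span of $\boldsymbol\sigma$. A supersingular point is represented by a point $s$ of the tower $\mathcal S(W)$ and an element $g\in G(\mathbb{A}^\ell)$. We attach to it the quadruple
$$\Big(U\oplus H(s),\quad\boldsymbol\sigma,\quad\big((L\cap U)\otimes\breve{\mathbb{Z}}_\ell\big)\oplus M(s),\quad(\mathrm{id}\oplus\eta(s))\,gK^\ell\Big).\tag{3.2}$$
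Its first entry is isometric to $V'$ by the Hasse–Minkowski theorem.

Conversely, let $(H,\boldsymbol\sigma',M,\eta K^\ell)$ consist of a space $H\cong V'$, a tuple $\boldsymbol\sigma'$ in $H$ with Gram matrix $T$, a special lattice $M$ that contains $\boldsymbol\sigma'$, and a class of proper isometries $\eta:V\otimes\mathbb{A}^\ell\to H\otimes\mathbb{A}^\ell$. Since $T$ is unimodular, $M$ is the orthogonal sum of the span of $\boldsymbol\sigma'$ and a special lattice for the positive definite space $\boldsymbol\sigma'^\perp$. By Witt's theorem, $\eta$ factors as in (3.2), uniquely up to $\mathrm{SO}(W)(\mathbb{A}^\ell)$. Theorem 1.2 (b) now shows that (3.2) is a bijection onto the isomorphism classes of these quadruples.

Every Gram matrix $T$ of an element of $\mathcal C_{\mathbf k}(L_\Lambda)$ with $|\mathbf k|<d^+$ occurs in $\mathcal C_{\mathbf k}(L)$. Indeed, $V$ represents $T$ at the primes other than $\ell$, because $V'$ does. It represents $T$ over $\mathbb{R}$, because $T$ has signature $(|\mathbf k|,r)$. The self-dual lattice $L\otimes\mathbb{Z}_\ell$ represents $T$, because $T$ is unimodular of smaller rank. Hence $V$ represents $T$, and weak approximation moves the representation into $L$.

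Taking $H=V'$ and summing over $T$, we obtain
$$\mathcal Y^{\mathrm{ss}}_{\mathbf k}(\overline{\mathbb{F}}_\ell)=G'(\mathbb{Q})\Big\backslash\big\{(M,\boldsymbol\sigma'):\ \boldsymbol\sigma'\in\mathcal C_{\mathbf k}(L_{M^\Phi})\big\}\times G(\mathbb{A}^\ell)/K^\ell.$$
By Theorem 1.2 (c), a face map omits an entry of $\boldsymbol\sigma'$ and leaves the other data unchanged. Sorting by $\Lambda=M^\Phi$ proves the statement on points.

A unimodular summand does not alter $\Lambda^\vee/\Lambda$, nor therefore $S_\Lambda$. So Theorem 1.2 (d) shows that this is an identification of varieties. Morphisms of reduced varieties are determined by their effect on points, which gives the assertion on face maps. ■

**3.3 Transfer of eigenvalues**

**Theorem 3.3.** *Suppose that $\deg_{\mathfrak m}X_K(V)<d^+/2$. Then there is a compact open subgroup $K'_\ell\subset G'(\mathbb{Q}_\ell)$ with*
$$\deg_{\mathfrak m}X_{K'_\ell K^\ell}(V')\le\deg_{\mathfrak m}X_K(V).$$

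*Proof.* Put $j=\deg_{\mathfrak m}X_K(V)$. By Lemma 1.1 (i) and Corollary 2.5, applied with $\rho=m$, we have
$$j=\deg_{\mathfrak m}\widetilde X_K(V)=\deg_{\mathfrak m}|Z_\bullet|=\deg_{\mathfrak m}|Y_\bullet|.$$
Lemma 3.1 shows that $H^j(\mathcal Y^{\mathrm{ss}}_\bullet)_{\mathfrak m}\ne0$. Filter $\mathcal Y^{\mathrm{ss}}_\bullet$ by the closed subdiagrams $\mathcal Y^{\le t}_\bullet$ of points of type at most $t$. For some $t$, we have
$$H^j(\mathcal Y_\bullet^{\le t},\mathcal Y_\bullet^{\le t-2})_{\mathfrak m}\neq0.$$

Each $\mathcal Y_{\mathbf k}^{\le t}$ is a disjoint union of proper varieties. The relative cohomology in degree $\mathbf k$ is therefore the product of the groups $H^b_c(S_\Lambda)$ over the strata in Proposition 3.2. Write
$$Z^\Lambda_\bullet=\Gamma_\Lambda\backslash\mathcal C_\bullet(L_\Lambda)\times G(\mathbb{A}^\ell)/K^\ell.$$
This is the diagram of Section 2.4 for the lattice $L_\Lambda\subset V'$. By Proposition 3.2, the rows of the first page of (1.1) are the cellular cochain complexes of the spaces $|Z^\Lambda_\bullet|$ with coefficients in the $\Gamma_\Lambda$-modules $H^b_c(S_\Lambda)$, up to truncation. Hence
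$$E_2^{a,b}=\bigoplus_\Lambda H^a\big(|Z^\Lambda_\bullet|,H^b_c(S_\Lambda)\big)\qquad\text{for }a\le d^+-2.$$

Some summand with $a+b=j$ has non-zero localization at $\mathfrak m$. By (1.2), we have $t\le2b+2$, and so
$$a+t\le2j+2<d^++2.$$
For $V'$ and $L_\Lambda$, the bound in Corollary 2.5 is $\min(d^++2,\,m-t-r)=d^++2-t$. This exceeds $a$. With $K_\Lambda=\mathrm{SO}(\Lambda)K^\ell$, we conclude that
$$H^a\big(\widetilde X_{K_\Lambda}(V'),H^b_c(S_\Lambda)\big)_{\mathfrak m}\ne0.$$

Let $K'_\ell\subset\mathrm{SO}(\Lambda)$ be the subgroup that acts trivially on $\Lambda^\vee/\Lambda$. The coefficient system comes from a representation of the finite group $\mathrm{SO}(\Lambda)/K'_\ell$. By both parts of Lemma 1.1, we have $\deg_{\mathfrak m}X_{K'_\ell K^\ell}(V')\le a\le j$. ■

*Proof of Theorem I.* Theorem 3.3 raises $d^+$ by two and does not raise the degree. We can therefore apply it $\lfloor d^-/2\rfloor$ times, each time with a new auxiliary prime. This proves (i).

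For (ii), we may now assume that $V$ is positive definite and that $\mathfrak m$ occurs in the space of functions on the finite set $X_K(V)$. Choose an irreducible algebraic representation $\xi$ of $\mathrm{SO}(V)$ whose highest weight has no zero entry, defined over a finite extension of $\mathbb{Q}_p$. Fix a $K_p$-stable lattice in it, and shrink $K_p$ until it acts trivially on the reduction of that lattice. The system $\mathfrak m$ still occurs.

Since the level is neat, the algebraic automorphic forms with values in this lattice form a free module. Its reduction is a direct sum of copies of the space of functions on $X_K(V)$, compatibly with the Hecke operators away from $S$. By the Deligne–Serre lifting lemma, $\mathfrak m$ is the reduction of the eigenvalues of an automorphic representation $\pi$ with $\pi_\infty\cong\xi^\vee$. Apply Theorem 1.4, and reduce a Galois stable lattice. ■

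## 4 Moving the negative index between real places

We return to a totally real field $F$ and work in the unrestricted setting. To conjugate the diagram $Y_\bullet$, we need the isomorphisms of Theorem 1.3 to be compatible with each other. This is part of the general theory, but in our case the verification is short.

**Lemma 4.1.** *Let $W$ be of Hodge signature and of odd dimension at least $3$. An automorphism of the tower $\mathrm{Sh}(W)$ that commutes with $\mathrm{SO}(W)(\mathbb{A})$ is the identity.*

*Proof.* Let $D^+$ be a component of $D(W)$, and let $\Delta\subset\mathrm{SO}(W)(F)$ be its stabilizer. On the image of $D^+\times\{1\}$, the automorphism has the form $[P,1]\mapsto[\beta(P),g]$ with $\beta$ holomorphic and $g$ fixed. For $\gamma\in\Delta$, we have $[\gamma P,1]=[P,\gamma^{-1}]$. Equivariance implies that $g\gamma g^{-1}$ is $F$-rational and that $\beta\gamma=g\gamma g^{-1}\beta$.

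The group $\Delta$ spans $\mathrm{End}_F(W)$. By the Skolem–Noether theorem, $g=\lambda g_0$ with $g_0\in\mathrm{GL}(W)$ rational and $\lambda\in\mathbb{A}^\times$. Both $\lambda^2$ and $\lambda^{\dim W}$ lie in $F$, so $g$ is rational, and we may take $g=1$. Then $\beta$ commutes with $\Delta$, and by real approximation with the identity component of the real group. Comparing stabilizers shows that $\beta(P)$ is the plane $P$ with one of its two orientations. Reversing the orientation is antiholomorphic. Hence $\beta$ is the identity, and equivariance finishes the proof. ■

**Proposition 4.2.** *Let $W$ and $W'$ be as in Theorem 1.3, but of any dimension at least $2$. There is a $\tau$-linear isomorphism of towers $\mathrm{Sh}(W)\to\mathrm{Sh}(W')$ that agrees with $c_\tau$ on all CM points.*

*Proof.* If $\dim W=2$, the varieties are finite sets, all points have complex multiplication, and $c_\tau$ is an equivariant bijection. If $\dim W$ is odd, Lemma 4.1 shows that $\varphi_x$ is independent of $x$, which is the claim.

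Otherwise, let $\widehat W$ and $\widehat W'$ be the sums of $W$ and $W'$ with the line $\langle1\rangle$. The maps $\mathrm{Sh}(W)\to\mathrm{Sh}(\widehat W)$ and $\mathrm{Sh}(W')\to\mathrm{Sh}(\widehat W')$ are injective and commute with $c_\tau$. They intertwine $\varphi_x$ with the isomorphism for $\widehat W$ on the adelic orbit of $x$, and hence everywhere, as that orbit is dense. So $\varphi_x$ agrees with $c_\tau$ on all CM points. ■

*Proof of Theorem II.* The spaces $V$ and $V'$ have the same determinant, so their negative indices have the same parity at each place. We can pass from one collection of indices to the other by steps that subtract two at one place and add two at another. Such a step changes two real Hasse invariants. The intermediate spaces therefore exist and can be taken isometric to $V$ at all finite places. We may assume that a single step, from $v$ to $v'$, leads from $V$ to $V'$.

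Choose the lists of places for $V$ and $V'$ so that their first $r=d^--2$ entries agree. The last two entries are $v,v$ and $v',v'$, respectively. Form the diagrams $Y_\bullet$ and $Y'_\bullet$ as in (2.3), and choose $\tau\in\mathrm{Aut}(\mathbb{C})$ with $\tau\circ v=v'$.

The points of $Y_{\mathbf k}$ are the isomorphism classes of quadruples $(H,\boldsymbol\sigma,P,\eta K)$. Here $H\cong V$, $\boldsymbol\sigma\in\mathcal C_{\mathbf k}(H)$, $P\in D(\boldsymbol\sigma^\perp)$, and $\eta:V\otimes\mathbb{A}\to H\otimes\mathbb{A}$ is proper. The plane $P$ defines a Hodge structure on $H$ that is trivial on the span $U$ of $\boldsymbol\sigma$. If it has complex multiplication, then
$${}^\tau H=U\oplus{}^\tau(\boldsymbol\sigma^\perp)\cong V'.$$
So $c_\tau$ maps the CM points of $Y_{\mathbf k}$ to $Y'_{\mathbf k}$, and it preserves Gram matrices. It commutes with face maps, since these do not change $H$, its Hodge structure, or $\eta$.

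By Proposition 4.2, $c_\tau$ extends to a $\tau$-linear isomorphism between the parts of $Y_{\mathbf k}$ and $Y'_{\mathbf k}$ that belong to a given Gram matrix. Interchanging $V$ and $V'$, we see that the same Gram matrices occur on both sides. Since CM points are dense, we obtain a $\tau$-linear isomorphism of diagrams
$$Y_\bullet\cong Y'_\bullet,$$
compatible with the action of $G(\mathbb{A})$ on the towers.

It remains to include the circle bundles. Let $\mathcal N_W$ be the normal bundle of $\mathrm{Sh}(W)$ in $\mathrm{Sh}(W\oplus\langle1\rangle)$. Its fibre at $P$ is the dual of the isotropic line in $P\otimes\mathbb{C}$ that the orientation singles out. Its circle bundle is therefore the one defined by $\mathcal F(W)\to D(W)$. For $W_0\subset W$, the natural map from $\mathcal N_{W_0}$ to the restriction of $\mathcal N_W$ is an isomorphism.

These normal bundles thus form an algebraic line bundle $\mathcal N_\bullet$ on $Y_\bullet$, and the complement $\mathcal N^\times_\bullet$ of its zero section retracts onto $Z_\bullet$. Proposition 4.2, applied to $W$ and to $W\oplus\langle1\rangle$, shows that the isomorphism $Y_\bullet\cong Y_\bullet'$ lifts to a $\tau$-linear isomorphism $\mathcal N_\bullet^\times\cong\mathcal N_\bullet'^\times$.

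A $\tau$-linear isomorphism is an isomorphism of schemes, so it preserves étale cohomology and traces for finite étale maps. By Section 1.4, we obtain an isomorphism of Hecke modules $H^*(|Z_\bullet|,R)\cong H^*(|Z'_\bullet|,R)$. For $j<d^+=m-d^-$, Corollary 2.5 identifies the two sides in degree $j$ with $H^j(\widetilde X_K(V),R)$ and $H^j(\widetilde X_K(V'),R)$. The assertion on $X_K(V)$ and $X_K(V')$ follows from Lemma 1.1 (i). ■
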